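# The critical point of inverse-square percolation: the Imbrie–Newman conjecture and Cardy's exponent 2/3

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $J:\{1,2,\dots\}\to[0,\infty)$ satisfy $j^2J(j)\to1$. Join each pair $v,v'\in\mathbb Z$ independently with probability $1-e^{-\beta J(|v-v'|)}$. Let $\Gamma(0)$ be the cluster of the origin, and put
$$\Theta(\beta)=\mathbb P(|\Gamma(0)|=\infty),\qquad \chi(\beta)=\mathbb E|\Gamma(0)|.$$
Let $\beta_c$ be the critical point and $\theta_c=\Theta(\beta_c)$.

**Known results.** Newman and Schulman [NS] proved $0<\beta_c<\infty$. Aizenman and Newman [AN] proved $\beta_c\theta_c^2\ge1$, so the transition is discontinuous; see also [DGT]. We use both results. Imbrie and Newman [IN] conjectured that $\beta_c\theta_c^2=1$. Cardy [Ca], extending [AYH], predicted an essential singularity with exponent $2/(q+2)$ for the $q$-state Potts chain. Percolation is the case $q=1$.

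Dawson and Gorostiza [DG] studied the same marginal decay on the hierarchical lattice and asked what happens at the critical parameters. Bäumler and Hutchcroft [BH] found the hierarchical threshold and proved a hierarchical analogue of the Imbrie–Newman conjecture. They record the conjecture on $\mathbb Z$ as open. For the Ising chain, recent preprints of Bhattacharya [B1, B2] obtain the exact jump, a square-root cusp, and lower bounds on the subcritical susceptibility. To my knowledge, neither the jump nor any critical exponent was known for inverse-square percolation on $\mathbb Z$.

**Theorem 1 (Imbrie–Newman conjecture).** $\beta_c\theta_c^2=1$.

**Theorem 2.** Assume also that
$$\sum_j|j^2J(j)-1|<\infty.\tag{$*$}$$
There is $A=A(J)\in(0,\infty)$ such that:

1. $(\beta_c+\tau)\,\Theta(\beta_c+\tau)^2-1\sim A\tau^{2/3}$ as $\tau\downarrow0$.
2. $\log\chi(\beta_c-\tau)\sim\dfrac{2\pi}{\sqrt3\,A}\,\tau^{-2/3}$ as $\tau\downarrow0$.
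3. $\mathbb P_{\beta_c}(n\le|\Gamma(0)|<\infty)\sim\theta_c/(4\log n)$ as $n\to\infty$.
4. For each fixed $\beta>\beta_c$ close enough to $\beta_c$, $\ \mathbb P_\beta(n\le|\Gamma(0)|<\infty)\asymp n^{-2(\beta\Theta(\beta)^2-1)}$.

In particular, the product of the quantities in (1) and (2) tends to the universal constant $2\pi/\sqrt3$. The short-range part of $J$ is arbitrary.

We prove Theorem 2 by deriving Cardy's renormalization equations, and their derivatives in $\beta$, with error bounds. The continuous cutoff follows Hutchcroft [H]. The block argument builds on [NS, DGT], and Lemma 5(a) adapts [DGT, Lemma 2]. Lemma 2 combines the counting idea of [AKN] with a bootstrap in the spirit of [Ce]. We freely use the Harris and BK inequalities and the Russo and Mecke formulas.

## 2. The truncated model

Throughout, $\beta\in[\beta_c/2,2\beta_c]$ and all scales are large. Constants may depend on $J$, and $c_0$ is a sufficiently small constant.

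Realize the model as a Poisson multigraph $\omega$ of intensity $\beta J$. Let $\omega_t\uparrow\omega$ have independent increments and intensity $\beta J_t$, where
$$J_t(j)=J(j)(1-j^2/t^2)_+.$$
Edges of $\omega_t$ are shorter than $t$. Since $J(j)-J_r(j)\lesssim(j\vee r)^{-2}$, the edges born after time $r$ at a given vertex have total intensity $O(1/r)$.

Clusters of $\omega_t$ have exponential tails, locally uniformly in $(\beta,t)$. This justifies the differentiations below, for noninteger $t$. It also gives continuity in $\beta$, uniformly for bounded $t$.

The *mass* of a cluster $\Gamma$ of $\omega_t$ is $|\Gamma|/t$. The cluster is *big* if its mass is at least 2, and *small* otherwise. Let $a_v$ be the mass of the cluster of $v$. Fix a smooth nondecreasing $\varphi$, equal to 0 on $[0,1]$ and 1 on $[2,\infty)$. Define
$$\langle g\rangle=\mathbb E[g(a_0)/a_0],\qquad\theta_t=\langle a\varphi\rangle,\qquad y_t=\langle\varphi\rangle,\qquad K_t=\beta\theta_t^2.$$
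Thus $\theta_t$ is a smoothed density of big clusters, and $y_t$ is a smoothed count of them per length $t$.

**Locality.** Fix $D=10^4/\theta_c$ and $L=100D$. A cluster of the induced graph $\omega_t[V]$ *crosses* the interval $V$ if it comes within $t$ of both ends. An interval of length $Dt$ is *bad* if it has two crossing clusters, or one with fewer than $2t$ vertices.

For an interval $I$ of length at least $t$, let $I^+$ be its $(D+1)t$-neighbourhood. Call $I$ *tame* if $I^+$ contains no bad interval. A path that leaves $I^+$ from $I$ and returns crosses one of the margins twice, so in the tame case it can be shortcut. Hence:

**(T)** If $I$ is tame, connected vertices of $I$ are connected within $I^+$. Small clusters meeting $I$ lie in $I^+$. Big clusters meeting $I$ have at least $2t$ vertices in $I^+$.

**Irregularity.** Identify sets with counting measures and functions with densities. Write $\|\mu\|=t^{-1}\sup|\mu(I')|$, with the supremum over subintervals $I'$ of $I$. Put $\rho_t(I)=1$ if $I$ is not tame. Otherwise put
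$$\rho_t(I)=1\wedge\inf\Big\{\|\Gamma^--\theta_t1_{<z}\|+\|\Gamma^+-\theta_t1_{\ge z}\|+\Big(\sum_\Gamma|\Gamma|^2/t^2\Big)^{1/2}\Big\}.$$
The infimum is over $z\in\mathbb R$ and over $\Gamma^\pm$ that are distinct big clusters or empty. The sum is over the other clusters meeting $I$.

Call $I$ *cut* if at least two big clusters meet it. The variable $\rho_t(I)$ is increasing in $I$, is at least $1/t$, and is determined by $\omega_t[I^+]$. When it is less than 1, this graph also determines whether $I$ is cut. In that case (T) gives, for $v\in I$ at distance at least $(D+2)t$ from the ends,
$$v\in\Gamma^+\Rightarrow v\ge z-(D+2)t,\qquad v\in\Gamma^-\Rightarrow v\le z+(D+2)t.\tag{2.1}$$

Let $I_t=[-Lt,Lt]$ and $\rho_t=\rho_t(I_t)$. Let $1_{\rm cut}$ indicate that $I_t$ is cut. Define
$$p_t=\mathbb E1_{\rm cut},\qquad N_t=\mathbb E[\rho_t(\rho_t+1_{\rm cut})].$$

**Pivotal weights.** For $0<j<t$, consider the clusters of $0$ and $j$ in the graph induced on $[-t,t]^+$. If they coincide, put $w_t=0$. Otherwise $w_t$ is a product of one factor for each cluster. The factor is 1 if the cluster comes within $t$ of an end of $[-t,t]^+$, and $\min(1,\text{mass})$ otherwise. Thus
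$$w_t\ge(a_0\wedge1)(a_j\wedge1)1_{0\not\leftrightarrow j},$$
with equality when $[-t,t]$ is tame.

Let $\iota_t$ indicate that some big cluster meeting $I_t$ contains neither $0$ nor $j$. Define
$$\hat{\mathbb E}_t=t\sum_{j<t}J(j)\,\mathbb E,\qquad H_t=\hat{\mathbb E}_tw_t,\qquad M_t=\hat{\mathbb E}_t[w_t(\rho_t+\iota_t)].$$
When $\rho_t<1$, at most two big clusters meet $I_t$, and the small ones have mass at most $\rho_t$. So, for each $j$,
$$\mathbb Ew_t\lesssim p_t+\sqrt{N_t},\qquad\mathbb E[w_t(\rho_t+\iota_t)]\lesssim N_t.\tag{2.2}$$

## 3. One renormalization step

Fix $\delta\in(0,1)$. Suppose that $r$ and $R$ are large, $u$ is small, and
$$\theta_r\ge\theta_c/2,\qquad p_r\le u,\qquad N_r\le u^{3/2},\qquad R\le u^{-1/10}.$$
Put
$$s=Rr,\qquad\sigma=u^{1/4},\qquad N'=N_r+u^2,\qquad q=R^{1-(1-\delta)K_r}.$$

A block $B_i=[(i-1)r,(i+1)r]$, with $|i|\le3LR$, is a *defect* if it is cut at time $r$ or $\rho_r(B_i)>\sigma$. This has probability at most $2u$. These events are independent for indices more than $3D$ apart.

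Let $\mathcal O$ be the event that the indices of all defects are within $10L$ of each other. Let $\mathcal O_0$ be the event that they all satisfy $|i|\le10L$.

**Lemma 1.** The following hold with constants independent of $r,R,u$.

(a) $|\theta_s-\theta_r|\lesssim\sqrt{N'/R}$ and $p_s\lesssim qu+N'+R^2u^2$.

(b) The event $\mathcal O$ contributes $O((1+q)R^{-1/2}N')$ to $N_s$. Its complement contributes $O(R^2u^2)$.

(c) The lengths $j<r$ contribute $O\big((1+q)R^{-1/2}(M_r+H_r\sqrt{N'})\big)$ to $M_s$ on $\mathcal O_0$, and $O(R^2uH_r)$ on its complement. The lengths $j\ge r$ contribute $O(RN_s)$.

*Proof.* Independence gives $\mathbb P(\mathcal O^c)\lesssim R^2u^2$. Call the edges of $\omega_s\setminus\omega_r$ *late*.

*Step 1: the configuration at time $r$.* On $\mathcal O$, let $z_0$ be the centre of the leftmost defect, rounded to an integer. Take $z_0=0$ if there is no defect, and also when working on $\mathcal O_0$. We need only describe the clusters meeting $\frac32I_s$. So if $|z_0|>2Ls$, we ignore the defects and reset $z_0=0$. Put $Z=z_0+11I_r$.

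A nondefective block meets exactly one big cluster, and adjacent nondefective blocks share it. This gives clusters $S^-$ and $S^+$ on the two sides of $Z$, possibly equal. We call them *spines*. By (T), two points of a spine are connected within distance $O(r)$ of the interval between them.

Call the other clusters meeting $\frac32I_s$ *debris*. Each piece has diameter $O(r)$, and has mass at most $\sigma$ unless it lies in $Z$. The sum $\Sigma$ of their squared masses is $O(1+R\sigma^2)=O(1)$.

Put $\rho_Z=1$ if a defect lies farther than $10Dr$ from $z_0$, and $\rho_Z=\rho_r(z_0+I_r)$ otherwise. Put
$$X_i=1_{\rho_r(B_i)<1}\,\frac1r\sum_{ir\le v<(i+1)r}(\varphi(a_v)-\theta_r),\qquad\Phi=\max\Big|\sum X_i\Big|+\Big(\sum\rho_r(B_i)^2\Big)^{1/2}.$$
Here only blocks farther than $Lr/2$ from $z_0$ are used, and the maximum is over intervals of indices.

The $X_i$ have finite range of dependence, with $|X_i|\lesssim\rho_r(B_i)$ and $|\mathbb EX_i|\lesssim N_r$. Doob's inequality on residue classes gives $\mathbb E\Phi^2\lesssim RN_r$, even if all blocks are used. Summing over possible centres gives $\mathbb E[\rho_Z^2;\mathcal O]\lesssim RN'$.

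For some $z$ we have, on $\frac32I_s$ and in units of $r$,
$$\|S^--\theta_r1_{<z}\|+\|S^+-\theta_r1_{\ge z}\|+\sqrt\Sigma\lesssim\rho_Z+\Phi.\tag{3.1}$$
If $S^-=S^+$, the first two terms are replaced by $\|S^--\theta_r\|$. Indeed, $\Phi$ controls the outer blocks, where $\varphi$ is the indicator of the spine. If $\rho_Z>c_0$, the interval $Z$ contributes $O(1)$. If $\rho_Z\le c_0$, then (T) and (2.1) identify the spines with the clusters in the definition of $\rho_Z$.

*Step 2: the late edges.* Condition on $\omega_r$. Let $T$ be the sum, over late edges, of the masses of the debris at their endpoints. It is compound Poisson, with mean $O(\Sigma)$ and jumps at most $2\sqrt\Sigma$. Its first three moments are therefore $O(\Sigma)$.

Let $\mathcal C$ be the event that 150 distinct pieces of debris, each of mass at most $\sigma$, are joined consecutively by late edges. Even after adding two prescribed edges, this requires a run of 50 pieces joined by random edges. The first edge of the run has total intensity $O(R)$, and each further edge has intensity $O(\sigma)$. So, with or without such additions,
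$$\mathbb P(\mathcal C\mid\omega_r)\lesssim R\sigma^{48}\le u^{10}.$$

Outside $\mathcal C$, paths in $\frac32I_s$ that avoid the spines have diameter at most $Ds/10$. Any $V\subset I_s^+$ of length $Ds$ contains an interval $V'$ of length $Ds/3$ at distance at least $s$ from $Z$ and from the ends of $V$. Every crossing of $V$ meets the spine in $V'$. That part of the spine is connected within $V$ and has at least $2s$ vertices. Thus $I_s$ is tame, and (3.1) gives
$$\rho_s\lesssim\rho^*:=(\rho_Z+\Phi+T)/R+|\theta_s-\theta_r|.$$
Likewise, the time-$s$ average of $\varphi(a_v)$ over $[0,s)$ is $\theta_r+O((\rho_Z+\Phi+T)/R)$. Taking expectations proves the first bound in (a). It follows that $\mathbb E[(\rho^*)^2;\mathcal O]\lesssim N'/R$.

Let $\mathcal U$ be the event that $S^-\ne S^+$ and no late edge within $2s$ of $z_0$ joins them. Given $\omega_r$, it is independent of $T$. For $r\le t\le s$, at least $(\theta_r-\sigma)^2t^2/2-Crt$ pairs in $S^-\times S^+$ have distance in $(r,t)$. Integrating $\partial_tJ_t(j)=2j^2J(j)/t^3$ gives
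$$\mathbb P(\mathcal U\mid\omega_r)\lesssim q/R.$$

Outside $\mathcal C$, a cut at time $s$ requires $\mathcal U$ or $\rho^*\gtrsim1$. For each of the $O(R)$ possible centres, the event that it is $z_0$ and $S^-\ne S^+$ has probability $O(u)$. The integral of $\rho_Z$ over this event is $O(N')$. The integral of $\Phi$ is $O(u\sqrt{RN_r})$, because $\Phi$ is independent of the defect at that centre. Summing proves (b) and the rest of (a).

*Step 3: pivotal weights.* Let $j<r$ and work on $\mathcal O_0$. If $w_s>0$, the time-$r$ clusters $\Gamma,\Gamma'$ of $0,j$ are distinct, and no late edge joins them. Put $\gamma=1$ if $\Gamma$ is a spine. Otherwise let $\gamma$ be its mass plus the number of late edges at $\Gamma$ that do not go to $\Gamma'$. Define $\gamma'$ symmetrically. Then $w_s\le\gamma\gamma'$.

Let $\nu\in\{0,1,2\}$ count the endpoints joined to a spine within $[-s,s]^+$ at time $s$. Outside $\mathcal C$, an endpoint not so joined has time-$s$ mass at most $\gamma(1+T)/R$, or $\gamma'(1+T)/R$ respectively. If $\nu=2$ and $w_s>0$, then $\mathcal U$ holds.

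If also $\iota_s=1$, then either $\rho^*\gtrsim1$, or $\nu=0$, or $\nu=1$ and $\mathcal U$ holds. The last two cases force $\iota_r=1$ or $\rho_Z=1$. Hence, outside $\mathcal C$,
$$w_s(\rho_s+\iota_s)\lesssim\gamma\gamma'(1+T)^2(1_{\mathcal U}+R^{-1})(\rho^*+\iota_r/R).$$

By Mecke's formula, $\gamma\gamma'$ contributes a factor $O(w_r)$, at the cost of adding at most two late edges at debris. These edges do not affect $\mathcal U$, and they increase $T$ by $O(\sqrt\Sigma)$. Therefore
$$\mathbb E[w_s(\rho_s+\iota_s)\mid\omega_r]\lesssim w_r\,\frac{1+q}R\Big(\frac{\rho_Z+\iota_r+\Phi}R+\sqrt{N'/R}\Big)+w_ru^{10}.$$
The weight $w_r$ is independent of $\Phi$ and of the defects beyond $10Dr$. Multiplying by $sJ(j)$ and summing proves the first assertion of (c).

For arbitrary $\omega_r$, a factor of $w_r$ that is less than 1 can increase only if a late edge touches that cluster. So $\mathbb E[w_s\mid\omega_r]\lesssim w_r$. The event $\mathcal O_0^c$ is independent of $w_r$ and has probability $O(Ru)$, which gives the second assertion. The third follows from (2.2). ∎

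## 4. The critical model, and the proof of Theorem 1

For every $\beta$ and fixed $m>0$,
$$\mathbb P\big(\{a_0\ge m\}\,\triangle\,\{|\Gamma(0)|=\infty\}\big)\to0\qquad(t\to\infty).\tag{4.1}$$
Indeed, a cluster of mass less than $\varepsilon$ grows again with probability $O(\varepsilon)$. A cluster of mass at most $m$ never grows with probability at least $e^{-Cm}$. Hence
$$\mathbb P(\varepsilon\le a_0\le m)\le e^{Cm}\,\mathbb P(\varepsilon t\le|\Gamma(0)|<\infty)\to0.$$
This proves (4.1). In particular, $\theta_t\to\Theta(\beta)$.

**Lemma 2.** At $\beta_c$ there are $D_0,\varepsilon>0$ such that, for all large $t$, an interval of length $D_0t$ has two crossing clusters in $\omega_t$ with probability at most $1-\varepsilon$.

*Proof.* Choose $\varepsilon$ so that, with probability at least $10\varepsilon$, no edge of $\omega_t$ longer than $t/4$ passes over a given point.

Call a cluster of $\omega_t[-2b,2b]$ *exiting* if it has an edge of $\omega_t$ to the outside. Let $m(b)$ count the exiting clusters meeting $[-b,b]$. Let $k=k(b)\ge1$ be the least integer with $\mathbb P(m(b)\le k)\ge1-\varepsilon$. Put $d=\min(t/4,c_1b/k^2)$.

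*Claim.* Choose $d_0$ large and then $c_1$ small. Fix $D_1$, let $t$ be large, and suppose $b\le D_1t$ and $d\ge d_0$. Then there is a half-integer $z\in[-b/2,b/2]$ such that, with probability at least $1-4\varepsilon$, at most one exiting cluster has an edge of length at most $d$ over $z$.

To prove this, choose $j_0$ with $j^2J(j)\ge\frac12$ for $j\ge j_0$. Consider the scales $d'=d,d/2,d/4,\dots$ that are at least $d_0$. Let $Q_{d'}(z)$ count the pairs in $[z-d',z+d']$ that are at distance at least $j_0$ and lie in distinct exiting clusters.

On the pairs in $[-b,b]$ with distance in $[j_0,2d']$, mark a Poisson subprocess of edges of intensity $c/d'^2$. The number of marked edges has variance $O(b/d')$. Adding such an edge lowers $m(b)$ by one if it joins distinct exiting clusters, and otherwise leaves $m(b)$ unchanged.

Apply Mecke's formula and Cauchy–Schwarz to the covariance of $m(b)\wedge(k+1)$ with the number of marked edges. This gives
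$$\operatorname{avg}_z\ d'^{-2}\,\mathbb E[Q_{d'}(z);\,m(b)\le k+1]\lesssim k\sqrt{d'/b}.$$
Choose $z$ for which the sum of these quantities over $d'$ is $O(\sqrt{c_1})$.

A vertex whose cluster has mass at least $5D_1$ belongs to an exiting cluster. By (4.1), the ergodic theorem and the maximal ergodic inequality, with probability at least $1-\varepsilon$ every interval $[z-d',z+d']$ contains at least $\theta_cd'$ such vertices.

By Markov's inequality, with probability at least $1-3\varepsilon$ we also have $m(b)\le k$, and at every scale one cluster contains all but $\theta_cd'/8$ of the exiting vertices. These clusters agree at consecutive scales. Call the common cluster $S$.

Suppose that an edge over $z$ of length in $(d'/2,d']$ lies in another exiting cluster. After it is deleted, $m(b)\le k+1$, and one of its endpoints still exits and is separated from $S$. That endpoint lies in at least $\theta_cd'/2$ pairs counted by $Q_{d'}(z)$. Such edges have intensity $O(1/d')$ per vertex. The shortest edges are treated at the smallest scale, at the cost of a factor $O(d_0)$. By Mecke's formula, the expected number of offending edges is $O(d_0\sqrt{c_1})\le\varepsilon$. This proves the Claim.

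Place a large fixed number of translates of $[-2b,2b]$ in each of $(\mu b,2\mu b)$ and $(-2\mu b,-\mu b)$. Take the constant $\mu$ so large that, with probability close to one, no edge joins two translates. The events of the Claim are then nearly independent. So with probability at least $1-\varepsilon/2$, one of them holds on each side.

In that case, all but two of the clusters counted by $m(\mu b)$ use an edge longer than $d$ over one of the chosen points. The expected number of such edges touching $[-2\mu b,2\mu b]$ is $O(1+\log(b/d))$. Thus
$$k(\mu b)\le C\big(1+\log k(b)+\log_+(b/t)\big),$$
where $C$ does not depend on $D_1$.

Start at $b=\lceil\sqrt t\rceil$, where counting outgoing edges gives $k(b)\lesssim\log t$. Iteration gives $k(b)=O(1)$ when $b$ reaches $t$, and $k(b)\lesssim1+\log(b/t)$ afterwards. After boundedly many further steps, $d=t/4$. This fixes $D_1$.

Now, with probability at least $6\varepsilon$, the event of the Claim holds and no longer edge passes over $z$. Then any interval containing $[-3b,3b]$ has at most one crossing cluster. ∎

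**Lemma 3.** At $\beta_c$, $\ p_t+N_t\to0$.

*Proof.* Fix a large $R$, put $s=Rr$ and $\sigma=1/R$, and let $r\to\infty$. By Lemma 2 and independence, outside probability $O(Re^{-c\sqrt R})$ no subinterval of $3I_s$ of length $\sqrt R\,r$ has two crossing clusters in $\omega_r$.

By (4.1), $\mathbb E[a_0^{-1};a_0\ge\sigma]\to0$. So, with probability tending to one, no cluster of mass at least $\sigma$ has its leftmost or rightmost point in $3I_s$. Every such cluster meeting $3I_s$ therefore traverses it, and there is at most one. By (4.1) and the ergodic theorem there is exactly one, $S$, and $\|S-\theta_c\|\to0$ in probability.

The other clusters meeting $\frac32I_s$ have diameter $O(\sqrt R\,r)$. The sum of their squared masses tends to zero in probability, because $\mathbb E[a_0;a_0<2]\to0$. By shortcutting excursions, two points of $S\cap\frac32I_s$ are connected within distance $O(\sqrt R\,r)$ of the interval between them.

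Step 2 of Lemma 1 now applies with the single spine $S$. Outside probability $O(Re^{-c\sqrt R}+R\sigma^{48})+o(1)$, the interval $I_s$ is tame and not cut, and $\rho_s=o(1)$. Let $R\to\infty$. ∎

**Proof of Theorem 1.** By [AN], it suffices to exclude $\beta_c\theta_c^2>1$. Suppose this inequality holds. Choose $\delta$ so that $q\le R^{-\delta}$ whenever $(\beta,\theta_r)$ lies in a fixed neighbourhood of $(\beta_c,\theta_c)$.

For a large fixed $R$ and all small $u$, Lemma 1 shows that $p_r\le u$ and $N_r\le u^{3/2}$ imply
$$p_{Rr}\le u/2,\qquad N_{Rr}\le(u/2)^{3/2},\qquad|\theta_{Rr}-\theta_r|\le\sqrt u.$$
By Lemma 3 and continuity, the hypotheses hold for some $r$ and some $\beta<\beta_c$, with $u$ and $|\theta_r-\theta_c|$ as small as we wish. Iteration keeps $\theta_{R^kr}$ near $\theta_c$ for all $k$. Hence $\Theta(\beta)>0$, a contradiction. ∎

## 5. Exact equations and a priori bounds

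Assume $(*)$ from now on. A dot denotes $d/d\ell$, where $\ell=\log t$. Put
$$F=-\partial_\beta y,\qquad G=\partial_\beta\theta\ge0,\qquad\Lambda=1+|F|+G,$$
$$\Delta g(a,a')=g(a+a')-g(a)-g(a'),\qquad[h]=\frac2t\sum_{j<t}j^2J(j)\,\mathbb E[h(a_0,a_j);0\not\leftrightarrow j].$$
Russo's formula and translation invariance give
$$\frac d{d\ell}\langle g\rangle=\langle g-ag'\rangle+\beta[\Delta g],\qquad\partial_\beta\langle g\rangle=t\sum_jJ_t(j)\,\mathbb E[\Delta g(a_0,a_j);0\not\leftrightarrow j].\tag{5.1}$$

Call a pair $(g,h)$ *admissible* if:

- $g$ is $C^2$ and $g(0)=g'(0)=0$;
- $h$ is symmetric and Lipschitz, and $h(a,0)=0$;
- both depend only on their arguments truncated at 2;
- $g(2)+\theta_t^2h(2,2)=0$.

Write $\Psi(g,h)=\langle g\rangle+[h]$. Let $\Psi'$ be its $\beta$-derivative with $g$ and $h$ held fixed. Then
$$\dot\theta=\Psi_1,\qquad\dot y=(1-K)y+\Psi_2,\tag{5.2}$$
where $\Psi_1=\Psi(-a^2\varphi',\beta\Delta(a\varphi))$ and $\Psi_2=\Psi(K\varphi-a\varphi',\beta\Delta\varphi)$. Both pairs are admissible.

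Let $\pi_t$ be the probability that no path of $\omega_t$ joins $(-\infty,-Lt/2)$ to $(Lt/2,\infty)$. Let $\vartheta_t=\mathbb P(\Gamma(0)\not\subset[-2Dt,2Dt])$, in the untruncated model.

**Lemma 4.** Suppose $\theta_t\ge\theta_c/2$ and $N_t\le\frac12$. At time $t$:

(a) $|\Psi|\lesssim N$ and $|\Psi'|\lesssim M$ for admissible pairs.

(b) $p+N\asymp y+N\asymp\pi+N$.

(c) Up to errors $O(M+p+\sqrt N)$,
$$F=\hat{\mathbb E}[w;\text{ both clusters big}],\qquad G=\hat{\mathbb E}[w;\text{ exactly one big}],\qquad H=F+G.$$

(d) $\theta\le\mathbb P(|\Gamma(0)|\ge t)\le\theta+CN$ and $\vartheta\le\theta+CN$.

*Proof.* Let $\kappa(\Gamma,\Gamma')$ be $2t^{-2}$ times the sum of $|v-v'|^2J(|v-v'|)$ over $v\in\Gamma$, $v'\in\Gamma'$ with $|v-v'|<t$. For clusters of masses $a,a'$, we have $\kappa\lesssim aa'$ and $\sum_{\Gamma'}\kappa(\Gamma,\Gamma')\lesssim a$.

If $v=\max\Gamma$, put
$$\psi(v)=g(a)+\sum_{\Gamma':\,\max\Gamma'>v}h(a,a')\kappa(\Gamma,\Gamma').$$
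Put $\psi(v)=0$ at other vertices. Let $\bar\psi$ be $t$ times the average of $\psi$ over $[0,t)$. Translation invariance gives
$$\Psi=\mathbb E\bar\psi,\qquad\Psi'=t\sum_jJ_t(j)\,\mathbb E\nabla_j,$$
where $\nabla_j$ is the change in $\sum_v\psi(v)$ on adding the edge $\{0,j\}$. If that edge merges $\Gamma$ and $\Gamma'$, then
$$\begin{aligned}\nabla_j={}&\Delta g(a,a')-h(a,a')\kappa(\Gamma,\Gamma')+\sum_{\Gamma''}\big(h(a+a',a'')-h(a,a'')\big)\kappa(\Gamma,\Gamma'')\\&+\sum_{\Gamma''}\big(h(a+a',a'')-h(a',a'')\big)\kappa(\Gamma',\Gamma''),\end{aligned}\tag{5.3}$$
where $\Gamma''$ ranges over the other clusters.

Tile the complement of $I_t^+$ by intervals of length $Dt$. Let $n$ be the number of consecutive bad tiles starting next to $I_t^+$, added over both sides. It is independent of $\omega_t[I_t^+]$, and $\mathbb En\lesssim N$. We claim that
$$|\bar\psi|\lesssim\rho(\rho+1_{\rm cut})(1+n),\qquad|\nabla_j|\lesssim w(\rho+\iota)(1+n).\tag{5.4}$$

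Two distinct clusters cannot both traverse a tile that is not bad. This gives $|\bar\psi|\lesssim1+n$ and $|\nabla_j|\lesssim w(1+n)$. So we may assume $\rho\le c_0$ and, for the second bound, $\iota=0$.

Terms of $\bar\psi$ involving a small cluster then sum to $O(\rho^2)$. If a big cluster ends in $[0,t)$, it is $\Gamma^-$, the interval is cut, and $|z|\le(D+3)t$. By (2.1), all contacts between $\Gamma^-$ and $\Gamma^+$ lie well inside $I_t$. The definition of $\rho$ and $(*)$ therefore give
$$\kappa(\Gamma^-,\Gamma^+)=\theta^2+O(\rho).$$
Admissibility makes the remaining term of $\bar\psi$ equal to $O(\rho)$.

The same cancellation gives $\nabla_j=O(\rho)$ if both endpoint clusters are big. Otherwise, since $\iota=0$, one is the only big cluster meeting $I_t$ and the other has mass $w\le\rho$. Then (5.3) is $O(w^2+w\rho^2)$. This proves (5.4), and hence (a).

The same description shows that $y=t\,\mathbb P(0\text{ is the right end of a big cluster})+O(N)$ and that $y\lesssim\pi+N$. If $I_t$ is not cut and $\rho\le c_0$, its big cluster traverses $\frac12I_t$. So $\pi\lesssim p+N$. If $I_t$ is tame and cut, a big cluster ends in $I_t^+$. So $p\lesssim y+N$. This proves (b).

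For (c), evaluate the second formula in (5.1) on $\{\rho\le c_0,\iota=0\}$. Use (2.2) to replace $J_t$ by $J$.

For (d), note that $\mathbb E[a_0;a_0<2]\lesssim N$. This bounds, up to a constant, both $\mathbb P(1\le a_0<2)$ and the probability that the origin's cluster is small and later grows. Now use (T). ∎

The pairs $(0,\Delta(a\varphi))$ and $(\theta^2\varphi,\Delta\varphi)$ are also admissible. Differentiating (5.2) therefore gives
$$\dot G=\Psi_1'+O(N),\qquad\dot F=(1-K)F-\Psi_2'+\theta^2y+O(N).\tag{5.5}$$

**Lemma 5.** (a) For $t\ge r$ and $R\ge2$, $\ \pi_{Rt}\ge cR^{1-\beta\vartheta_r^2}\min(\pi_t,1/R)$.

(b) If $\beta\vartheta_r^2\le1-c_1$ and $\pi_r\ge c_1>0$, then $\chi\le C(c_1)\,r$.

*Proof.* (a) Put $s=Rt$, and call the edges of $\omega_s\setminus\omega_t$ late. A late edge is a *bridge* if its two endpoints have disjoint paths in $\omega_s$, avoiding that edge, to distance more than $2Dr$.

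Take $\asymp R$ integers in $[-s,s]$, spaced at least $2Lt$ apart. Call such a point $z$ *free* if no late edge touches $z+I_t$ and no bridge passes over $z$. Late edges over $z$ have total intensity $\beta\log R+O(1)$. The BK and Harris inequalities give
$$\mathbb P(z\text{ is free})\ge cR^{-\beta\vartheta_r^2}.$$

The set of free points is found by revealing the late edges, and then the edges having an endpoint within $2Dr$ of theirs. This reveals no edge of $\omega_t$ relevant to traversing $z+\frac12I_t$ for a free $z$. So each free point independently blocks all traversals with probability at least $\pi_t$. This proves (a).

(b) By (a), there is $R=R(c_1)$ such that $\pi_t\ge1/R$ for all $t=R^kr$. Independence of separated intervals gives $\mathbb Ea_0^2\le C(c_1)$ at these times. For fixed $\varepsilon<m$, the bounds
$$\mathbb P(\varepsilon\le a_0\le m)\le e^{Cm}\,\mathbb P(\varepsilon t\le|\Gamma(0)|\le mt)$$
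have a bounded sum over $k$. Taking $m$ large, we find $k\le k_0(c_1,\varepsilon)$ for which $\chi_t:=t\,\mathbb Ea_0\le3\varepsilon t$.

Russo's formula and BK give $\partial_t\chi_t\le C\chi_t^2/t^2$. Hence $1/\chi\ge1/(3\varepsilon t)-C/t$, and a small $\varepsilon$ finishes the proof. ∎

**Lemma 6.** There are $y_0,s_0>0$ with the following property for all $\beta$ near $\beta_c$. Suppose that
$$y_t\le y_0\quad\text{and}\quad|K_t-1|\le1/100\qquad\text{for }s_0\le t\le s.\tag{5.6}$$
Then on $[s_0,s]$ we have $N\lesssim y^2$, $M\lesssim y\Lambda$, $p\lesssim y$ and $H\lesssim\Lambda$. Moreover $|\dot y|\le y/50$ and $|\dot\Lambda|\le\Lambda/50$.

*Proof.* Apply Lemma 1 with $\delta=1/100$, $u=C(y_r+N_r^{2/3})$ and a large fixed $R$. Then $q\le R^{1/10}$. When $y_r$ and $N_r$ are small, Lemma 4 gives
$$N_{Rr}\le R^{-1/3}N_r+Cy_r^2,\qquad M_{Rr}\le R^{-1/3}M_r+C(y_r+\sqrt{N_r})\Lambda_r.\tag{5.7}$$

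Fix a small $\varepsilon$, and then take $y_0\ll\varepsilon$. If $N\le\varepsilon y$ and $M\le\varepsilon\Lambda$ on $[r,Rr)$, then (5.2) and (5.5) give the stated derivative bounds there. By (5.7), both inequalities hold at $Rr$ with $\varepsilon/2$ in place of $\varepsilon$. So they persist as long as (5.6) holds.

Dividing (5.7) by $y^2$ and by $y\Lambda$ then shows that $N/y^2$ and $M/(y\Lambda)$ stay bounded. By continuity in $\beta$, it remains to start this induction at $\beta_c$. There $y,N\to0$ and $K\to1$, by Lemmas 3 and 4 and Theorem 1.

Fix a small $\varepsilon'$. Suppose that $\sup N\ge\varepsilon'\sup y$ on $[R^k,R^{k+1}]$ for every large $k$. Then (5.7) gives $\pi_t\lesssim y_t+N_t\lesssim t^{-1/4}$. But $\beta_c\vartheta_r^2\to1$, so Lemma 5(a) gives $\pi_t\gtrsim t^{-1/5}$ along a geometric sequence. This is a contradiction.

Hence $\sup N<\varepsilon'\sup y$ on arbitrarily late intervals of this form. By (5.2), $\inf y\ge R^{-1}\sup y$ on such an interval. So $N\le\varepsilon y/2$ there, and this persists.

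Similarly, $\sup M\ge\varepsilon'\sup\Lambda$ on all late intervals would force $M\to0$ by (5.7), contradicting $\Lambda\ge1$. Using (5.5), we obtain $M\le\varepsilon\Lambda/2$ on a late interval. ∎

## 6. The renormalization equations

For $d>0$ put
$$k(d)=(1-d)_+^2,\qquad W(d)=\int_d^\infty k(z)\,\frac{dz}z.$$
Then $d\,e^{W(d)}\to e^{-3/2}$ as $d\to0$. For an admissible pair define
$$\psi_*(d)=g(\theta d)+2\theta^2(1-k(d))\,h(2,\theta d),$$
$$f=e^{2KW}\psi_*+g(2)(1-k)e^{KW},\qquad c(g,h)=\int_0^\infty f.$$
The function $f$ vanishes for $d\ge2/\theta$. If $|K-1|\le1/100$, then $|f|+d|f'|\lesssim d^{-1/50}$.

**Lemma 7.** Assume (5.6), with $s$ large and $y=y_s$ small. Put $\epsilon=1/300$. Then, at time $s$,
$$\Psi=c(g,h)\,y^2+O(y^{2+\epsilon}),$$
$$\Psi'=-2c(g,h)\,yF+2\theta h(2,2)\,yG+O(y^{1+\epsilon}\Lambda).$$

*Proof.* Use the setting of Lemma 1 with $\delta=1/100$, $R=y^{-1/100}$, $r=s/R$ and $u=Cy_r$. Lemma 6 gives $r\ge s_0$ and $1/r\le\sqrt{N_r}\lesssim u$. It also shows that $y_t$ and $\Lambda_t$ vary by at most a factor $R^{1/50}$ on $[r,s]$. Integrating (5.2) and (5.5) gives
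$$\begin{aligned}\theta_r&=\theta+O(y^{3/2}),&R^{1-K}y_r&=y+O(y^{3/2}),\\G_r&=G+O(y^{1/2}\Lambda),&R^{1-K}F_r&=F+O(y^{1/2}\Lambda).\end{aligned}\tag{6.1}$$

In (5.4), the event $n\ge1$ contributes $O(N^2)$ to $\Psi$ and $O(NM)$ to $\Psi'$. We discard it. By Lemma 1, $\mathcal O$ then contributes $O(R^{-1/3}y^2)$ to $\Psi$. The lengths $j\ge r$, together with $\mathcal O_0$ for $j<r$, contribute $O(R^{-1/3}y\Lambda)$ to $\Psi'$. Replacing $J_s$ by $J$ costs $O(N)$, by (2.2).

These errors are acceptable. So are errors $O(R^{10}\sigma y^2)$ in $\Psi$ and $O(R^{10}\sigma y\Lambda)$ in $\Psi'$, which we call *negligible*.

Call $v$ a *clean cut* if it is the right end of a big cluster of $\omega_r$ and $\rho_r(v+\frac12I_r)\le\sigma$. This is a local event. The proof of Lemma 4 gives
$$r\,\mathbb P(0\text{ is a clean cut})=y_r+O(N_r/\sigma^2).$$
Each clean cut has a defect within distance $3Dr$. There are at most $O(R)$ clean cuts in $3I_s$.

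*Computation of $\Psi$.* On $\mathcal O^c$, discard two events: that three defects are mutually more than $3D$ apart, and that $\rho_r>\sigma$ on the translate of $I_r$ centred at an extreme defect. Their total probability is $O(R^3u^3+R^2uN_r/\sigma^2)$. This remains negligible after multiplication by the $O(R^2)$ possible pairs of clean cuts.

What remains is a configuration with exactly two clean cuts. It has three successive big clusters, each of density $\theta+O(\sigma)$ on blocks. All debris has mass at most $\sigma$, and $\Sigma\lesssim R\sigma^2$. Let $ds$ be the distance between the two transition points $z$.

Outside conditional probability $O(R\sigma)$, no piece of debris meets two late edges, and $T\le\sigma$. Then the three clusters merge only through direct edges, and debris changes $\sum\psi$ by $O(\sigma)$.

In units of $s$, the continuum kernel of the late edges is $\min(z^{-2},R^2)-\min(z^{-2},1)$. Its integral over edges passing over one point is $\log R$. Its integral over edges passing over two points at distance $d\ge1/R$ is $W(d)$. Thus, by $(*)$ and up to $O(R\sigma)$:

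- the intensity between the middle cluster and each outer cluster is $K(\log R-W)$, and their $\kappa$ is $\theta^2(1-k)$;
- the intensity between the outer clusters is $KW$, and their $\kappa$ is $\theta^2k$.

If the middle cluster joins a neighbour, admissibility makes the total of $\psi$ vanish to this accuracy. The middle cluster stays isolated with probability $R^{-2K}e^{2KW}$, and then contributes $\psi_*$. All three clusters stay separate with probability $R^{-2K}e^{KW}$, which adds $g(2)(1-k)$. The conditional mean of the total is therefore
$$R^{-2K}f(d)+O(R\sigma).\tag{6.2}$$

For $d\ge D$, the two terms $\psi$ at the cuts are separately $O(\sigma)$. For smaller $d$, translation invariance lets us charge the total to the left cut. Clean cuts at these distances are independent, with intensity $Ry_r$ per length $s$, up to negligible errors.

Their distance determines $d$ up to $O(1/R)$, and distances $d=O(1/R)$ have been omitted. By the bounds on $f$ and $f'$, both effects change $\int f$ by $O(R^{-1/2})$. Integrating (6.2) and using (6.1) proves the first formula.

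*Computation of $\Psi'$.* We work on $\mathcal O_0^c$ with $j<r$, and use $|\nabla_j|\lesssim w_s$ and $\mathbb E[w_s\mid\omega_r]\lesssim w_r$. Discard the following events:

- $\rho_r>\sigma$ or $\iota_r=1$;
- two defects are more than $3D$ from each other and from the origin;
- $\rho_r>\sigma$ on the translate of $I_r$ at a defect with $|i|>10L$.

By independence, their total $\hat{\mathbb E}_r[w_r;\cdot\,]$-weight on $\mathcal O_0^c$ is
$$O\big(RuM_r/\sigma+H_r(R^2u^2+RN_r/\sigma^2)\big),$$
so they are negligible. There remains one distant clean cut, at signed distance $ds$ from the origin. Its occurrence is independent of the configuration in $I_r^+$. There are two cases at the origin.

*Both endpoint clusters are big.* By Lemma 4(c), this case has weight $F_r$, up to a negligible error. The configuration has two cuts, and adding $\{0,j\}$ removes one. So $\mathbb E[\nabla_j\mid\omega_r]$ is minus (6.2), evaluated at $|d|$. The second cut can lie on either side, and $\hat{\mathbb E}_s$ carries an extra factor $R$. The contribution is
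$$-2\,c(g,h)\,(R^{1-K}F_r)(R^{1-K}y_r).$$

*One endpoint cluster is small,* of time-$r$ mass $a=w_r\le\sigma$. This case has weight $G_r$, up to a negligible error. Late edges touch the small cluster with intensity $O(a)$. Given such an edge, outside probability $O(R\sigma)$ we have $\nabla_j=O(R\sigma)$. Indeed, the cluster either remains of mass $O(\sigma)$, or joins the other endpoint, or joins the opposite side of the single cut. In the last case admissibility applies.

If the cluster is untouched, the only nonnegligible term of (5.3) is $h(2,2)$ times its $\kappa$ with the big cluster across the cut. The cut survives with probability $R^{-K}+O(R\sigma)$. Hence
$$\mathbb E[\nabla_j\mid\omega_r]=R^{-K}h(2,2)\cdot2\theta\,\frac aR\,(1-|d|)_++O(aR\sigma).$$
Integrating over $d$ gives the contribution $2\theta h(2,2)\,G_r\,R^{1-K}y_r$.

Adding the two cases and using (6.1) proves the second formula. ∎

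We now evaluate the constants. Put $\phi(d)=\varphi(\theta d)$ and use $d\,W'=-k$. At $K=1$, the integrands for $\Psi_1$ and $\Psi_2$ are exact derivatives:
$$f_1=\theta\big(d^2e^{2W}(1-\phi)\big)',\qquad f_2=\big(d\,e^W-d\,e^{2W}\phi\big)'.$$
Their integrals are $-\theta e^{-3}$ and $-e^{-3/2}$. For general $K$ near 1, the integrals change by $O(|K-1|)$.

Set
$$x=K-1,\qquad Y=e^{-3/2}y,\qquad\xi=\partial_\beta x=\theta^2+2\beta\theta G,\qquad\eta=-\partial_\beta Y.$$
Note that $\xi\ge\theta^2$ and $\Lambda\asymp\xi+|\eta|$. Equations (5.2) and (5.5) and Lemma 7 give the following.

**Proposition 8.** Under the hypotheses of Lemma 7, with $E=|x|+Y^\epsilon$,
$$\dot x=-2Y^2+O(Y^2E),\qquad\dot Y=-xY-Y^2+O(Y^2E),\tag{6.3}$$
$$\frac d{d\ell}\binom\xi\eta=\left[\begin{pmatrix}0&4Y\\Y&-x-2Y\end{pmatrix}+O(YE)\right]\binom\xi\eta.\tag{6.4}$$

## 7. Proof of Theorem 2

Put $U=x-Y$ and $V=x+2Y$. By (6.3),
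$$\dot U=YU+O(Y^2E),\qquad\dot V=-2YV+O(Y^2E).\tag{7.1}$$
Without the errors, $U\sqrt V$ is conserved.

**The critical trajectory.** At $\beta_c$, both $x$ and $Y$ tend to 0. By (6.3), they are eventually positive and decreasing, and $x\asymp\int_\ell^\infty Y^2$. Integrating the equation for $U$ backwards from infinity gives $|U|\lesssim xE$. Hence $Y=x(1+O(x^\epsilon))$, and (6.3) gives
$$x=\frac1{2\ell}+O(\ell^{-1-\epsilon}),\qquad Y=\frac1{2\ell}+O(\ell^{-1-\epsilon}).$$
So $\theta_t-\theta_c\sim\theta_c/(4\ell)$, while $N=O(\ell^{-2})$. Lemma 4(d) proves part (3).

The matrix in (6.4) is now
$$\frac1{2\ell}\begin{pmatrix}0&4\\1&-3\end{pmatrix}+O(\ell^{-1-\epsilon}).$$
In the variable $\log\ell$, this is an integrable perturbation of a constant matrix with distinct eigenvalues $\frac12$ and $-2$. By Levinson's theorem [CL, Ch. 3, §8], there is a basis of solutions asymptotic to $\ell^{1/2}(4,1)$ and $\ell^{-2}(1,-1)$. Since $\xi\ge\theta^2$, the coefficient of the first is positive. Thus, at $\beta_c$,
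$$\partial_\beta U=\xi+\eta\sim\alpha\,\ell^{1/2}\qquad\text{for some }\alpha>0.$$

**Leaving the critical trajectory.** Let $\beta=\beta_c\pm\tau$ and $\ell\le\delta\tau^{-2/3}$. Suppose that $|(\xi,\eta)|\le B\ell^{1/2}$ up to the current scale, for all parameters between $\beta_c$ and $\beta$. Then $(x,Y)$ is within $B\tau\ell^{1/2}\le B\delta^{3/2}/\ell$ of its critical value.

In particular (5.6) holds, and the matrix above acquires an extra error $O(B\tau\ell^{1/2})$. The integral of this error is $O(B\delta^{3/2})$. For large $B$ and small $\delta$, Gronwall's inequality improves the assumed bound to $\frac12B\ell^{1/2}$. So the bound holds throughout this range.

It follows from (6.4) that
$$\frac d{d\ell}\big(\ell^{-1/2}\partial_\beta U\big)=O(\ell^{-1-\epsilon}+\tau\ell^{1/2}).$$
Integrate from a large fixed $\ell$, use continuity in $\beta$ there, and then integrate in $\beta$. The critical value of $U$ is $O(\ell^{-1-\epsilon})$. So at $\ell=\delta\tau^{-2/3}$, as $\tau\to0$,
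$$U=\pm\alpha\tau\ell^{1/2}\big(1+O(\delta^{3/2})+o(1)\big),\qquad V=\frac3{2\ell}\big(1+O(\delta^{3/2})+o(1)\big).$$

Define $A=(3\alpha^2/2)^{1/3}$ and $\lambda=A\tau^{2/3}$. Divide $x,Y,U,V$ by $\lambda$, and multiply $\ell$ by $\lambda$. The errors in (7.1) then vanish on compact sets as $\tau\to0$.

Let $\tau\to0$ and then $\delta\to0$. The rescaled trajectory converges locally uniformly to the solution with $U\sqrt V=\pm1$ and $V(0+)=\infty$. Since $Y=(V-U)/3$, this solution satisfies
$$\dot V=-\tfrac23\big(V^2\mp\sqrt V\big).\tag{7.2}$$

**Above $\beta_c$.** In (7.2), $U,V\to1$. So at a late rescaled time, $x/\lambda$ is arbitrarily close to 1 and $Y/\lambda$ is arbitrarily small. From then on, (6.3) makes $Y$ decay at exponential rate at least $\lambda/2$. The remaining change of $x$ is $O(Y^2/\lambda)$. Hence
$$\beta\Theta(\beta)^2-1=x_\infty\sim\lambda,$$
which is part (1).

For fixed small $\tau$, both $Y$ and $x-x_\infty$ are integrable in $\ell$. Therefore $Y\asymp t^{-x_\infty}$, and $\theta_t-\Theta(\beta)\asymp t^{-2x_\infty}$. Since $N\lesssim Y^2$, Lemma 4(d) gives part (4).

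**Below $\beta_c$.** In (7.2), $V$ reaches 0 at time
$$\frac32\int_0^\infty\frac{dV}{V^2+\sqrt V}=3\int_0^\infty\frac{dv}{1+v^3}=\frac{2\pi}{\sqrt3}.$$
As this time is approached, the rescaled $Y$ diverges and $-x/Y\to2$.

For the true flow, the ratio $\varrho=-x/Y$ satisfies
$$\dot\varrho=Y\big(2+\varrho-\varrho^2+O(E)\big)$$
while it is bounded. So the range $\frac32\le\varrho\le3$ is invariant while $y$ is small. In that range, $\dot Y\ge Y^2/4$. Consequently $y$ reaches a small fixed value $y_1$ at a scale $r$ with
$$\log r\sim\frac{2\pi}{\sqrt3\,\lambda}.$$

At this scale, $K-1\le-cy_1$ and $N\lesssim y_1^2$. If $y_1$ is small enough, Lemma 4 gives $\beta\vartheta_r^2\le1-c'y_1$ and $\pi_r\ge c'y_1$. Lemma 5(b) then gives $\chi\le Cr$, uniformly in $\tau$. Also $\chi\ge r\theta_r\ge cr$. Thus $\log\chi=\log r+O(1)$, which proves part (2). ∎
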